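# The full center of the elliptic algebra $\mathcal A_{q,p}(\widehat{sl}_N)$ and its Poisson structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the center of the completed elliptic algebra $\mathcal A_{q,p}(\widehat{sl}_N)$. It is trivial at noncritical rational levels. At level $-N$ it is freely generated by the modes of $N-1$ trace currents, whose Poisson brackets we compute exactly, including the contact terms. The main step is a theorem for every untwisted quantum affine algebra: its center at the critical level is the classical $q$-deformed $W$-algebra, as conjectured by Frenkel and Reshetikhin.

## 1. Introduction

### Previous results

Avan, Frappat, Rossi and Sorba [1] showed that $t(\zeta)=\operatorname{tr}L^+(q^{c/2}\zeta)L^-(\zeta)^{-1}$ is central in $\mathcal A_{q,p}(\widehat{sl}_2)$ at $c=-2$, with a bracket of the form $\{t,t\}=f\,t\,t$. They left open whether $t$ exhausts the center. For its modes they obtained a family of candidate brackets, depending on a choice of contours.

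The strongest later elliptic result is due to Avan, Frappat and Ragoucy [2]. They construct $N-1$ central currents for every $N$ and compute their brackets without contact terms. They state the recovery of those terms for general $N$ as an open problem. The recent paper [3] treats the central elements given by the quantum determinant.

For quantum affine algebras, central currents were constructed in [4]. Ding and Etingof [5] proved that they generate the singular vectors of generic critical Verma modules. Frenkel and Reshetikhin [6] computed their brackets in type $A$ using Wakimoto modules, and explicit type $A$ formulas for the currents appear in [8]. Frenkel and Reshetikhin conjectured that these currents generate the center [6, §1.2], and that the center is the Poisson algebra $W_{q,1}(\mathfrak g)$ [7, Conjecture 3]. To my knowledge, the full center has not been determined in either setting.

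### Setting

Let $\Bbbk$ be an algebraic closure of $\mathbb C(q)$, with compatible powers $q^a$ for $a\in\mathbb Q$. Let $\mathfrak g$ be simple of rank $r$, with weight lattice $P$, highest root $\theta$, and $(\alpha,\alpha)=2$ for short roots. Put $q_i=q^{(\alpha_i,\alpha_i)/2}$ and $h=(\rho,\theta)+(\theta,\theta)/2$. For $sl_N$, $h=N$.

Let $U$ be the untwisted quantum affine algebra at level $c\in\mathbb Q$. Its generators are $e_i,f_i$ $(0\le i\le r)$ and $K_\mu$ $(\mu\in\ell^{-1}P)$, where $\ell\geq1$ is any fixed integer. We have $K_{\alpha_0}=\gamma K_{-\theta}$ with $\gamma=q^c$. The principal degree is $|e_i|=1$, $|f_i|=-1$. Set
$$\widetilde U=\varprojlim U/I_n,$$
where $I_n$ is the left ideal generated by the elements of degree at least $n$.

The center at $c=-h$ has a Poisson bracket. Work over $\Bbbk[\varepsilon]/(\varepsilon^2)$ with $\gamma^2q^{2h}=1+\varepsilon$, choose lifts, and write $[a,b]=\varepsilon\{a,b\}$. The bracket of [1] is $2\ln q$ times this one.

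For $N=2$, $\mathcal A=\mathcal A_{q,p}(\widehat{sl}_2)$ is the algebra defined by RLL relations in [9] and used in [1]. For $N\ge3$, we use the definition of [10], by twisting $U$. Both are recalled in §5. They are algebras over $\Bbbk[[p^{1/N}]]$, and $\widetilde{\mathcal A}$ denotes the completion with respect to $I_n+p^n\mathcal A$.

We say that series $t_i(z)=\sum_n t_{i,n}z^{-n}$ *freely generate* a commutative algebra if its elements are exactly the sums $\sum_\nu P_\nu t_\nu$, each with a unique such expression. Here $t_\nu$ runs over the monomials in the $t_{i,n}$ with $n>0$, and $P_\nu$ is a polynomial in the $t_{i,n}$ with $n\le0$. Write $\delta(x)=\sum_{n\in\mathbb Z}x^n$.

### Results

**Theorem A.**

1. If $c\ne-N$, the center of $\widetilde{\mathcal A}$ is $\Bbbk[[p^{1/N}]]$.
2. If $c=-N$, the center is $Z[[p^{1/N}]]$, where $Z$ is freely generated by the traces over the fundamental modules,
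$$t_k(z)=\operatorname{tr}_{V_k}L^+(q^{-1}\zeta)L^-(\zeta)^{-1},\qquad z=\zeta^N,\quad 1\le k<N.$$
3. Put $t_0=t_N=1$. For $k\le l$,
$$\begin{aligned}\{t_k(z),t_l(w)\}={}&\sum_{n\ne0}\frac{(q^{kn}-q^{-kn})(q^{(N-l)n}-q^{-(N-l)n})}{q^{Nn}-q^{-Nn}}\Big(\frac wz\Big)^nt_k(z)t_l(w)\\
&+\sum_{j=1}^{\min(k,N-l)}\delta\Big(\frac{w}{q^{l-k+2j}z}\Big)t_{k-j}(q^jz)\,t_{l+j}(q^{-j}w)\\
&-\sum_{j=1}^{\min(k,N-l)}\delta\Big(\frac{z}{q^{l-k+2j}w}\Big)t_{k-j}(q^{-j}z)\,t_{l+j}(q^{j}w).\end{aligned}$$

For $N=2$, the modes of the single current therefore satisfy
$$\{t_n,t_m\}=\sum_{j\in\mathbb Z}\frac{q^j-q^{-j}}{q^j+q^{-j}}\,t_{n-j}t_{m+j}-(q^{2n}-q^{-2n})\delta_{n+m,0}.$$
This is the "$k=0$" bracket of [1] plus a central term that is absent there. So Theorem A settles the exhaustion question of [1], removes its contour ambiguity, and supplies the contact terms missing in [1, 2].

For general $\mathfrak g$, let $b(n)$ be the matrix with entries $q^{n(\alpha_i,\alpha_j)}-q^{-n(\alpha_i,\alpha_j)}$, $1\le i,j\le r$. Put
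$$G_{ij}(n)=(q_i^n-q_i^{-n})(q_j^n-q_j^{-n})\,(b(n)^{-1})_{ij}.$$
The free fields of [7] are
$$Y_i(z)=y^{\omega_i}\exp\sum_{n\ne0}\xi_{i,n}z^{-n},\qquad\{\xi_{i,n},\xi_{j,n'}\}=G_{ij}(n)\delta_{n+n',0},$$
with $y$ Poisson central. Let $\mathcal H$ be the algebra $\Bbbk[y^{\pm\omega_i},\xi_{i,n}]$, completed by degree in the $\xi_{i,n}$ with $n>0$. Let $\chi_V(z)$ be the $q$-character of $V$ with $Y_{i,a}$ replaced by $Y_i(az)$. The currents $t_V(z)$ are defined in §2.

**Theorem B.** For every simple $\mathfrak g$:

1. If $c\ne-h$, the center of $\widetilde U$ is $\Bbbk$.
2. If $c=-h$, the center $Z$ is freely generated by $t_i(z)=t_{V_i}(z)$, $1\le i\le r$.
3. The assignment $t_V(z)\mapsto\chi_V(z)$ defines an injective Poisson homomorphism $Z\to\mathcal H$.

This proves the Frenkel–Reshetikhin conjecture for indeterminate $q$ and the completion above, the $W$-algebra being the one generated by the modes of $q$-characters. The completion in [6] is finer than ours and maps to it. We do not treat numerical $p$, or prove an RLL presentation for $N\ge3$.

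## 2. The central currents

We use the conventions of [10]:
$$\Delta e_i=e_i\otimes1+K_{\alpha_i}\otimes e_i,\qquad\Delta f_i=f_i\otimes K_{\alpha_i}^{-1}+1\otimes f_i,\qquad S^2=\operatorname{Ad}q^{-2\rho-2hd}.$$
The universal $R$-matrix is $\mathcal R=\Theta q^{-T}$. Here $T=T'+\bar T$, $T'=c\otimes d+d\otimes c$, and $\bar T$ is the canonical element of the finite Cartan subalgebra. Symbols such as $q^T$ are adjoined formally and act through weights. We have $\Theta=\sum_\beta\Theta_\beta$, with $\Theta_\beta\in U^+_\beta\otimes U^-_{-\beta}$ and $\Theta_0=1$, and
$$\mathcal R\Delta=\Delta^{op}\mathcal R,\qquad(\Delta\otimes1)\mathcal R=\mathcal R_{13}\mathcal R_{23},\qquad(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}.$$
The anti-involution $\iota$ that exchanges $e_i$ with $f_i$ and fixes $K_\mu$ satisfies $(\iota\otimes\iota)\Theta=\Theta_{21}$ [11].

The letters $V,W$ denote finite-dimensional type 1 modules of level zero. Rescaling $e_0$ by $z$ and $f_0$ by $z^{-1}$ gives the module $(V_z,\pi_z)$. Let $R_{VW}(x)$ be the action of $\mathcal R$ on $V_x\otimes W$, a power series in $x$. We use four known facts.

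**(Q1)** [7] The Grothendieck ring is the polynomial ring on the fundamental modules $(V_i)_a$, $a\in\Bbbk^\times$. The $q$-character embeds it in $\mathbb Z[Y_{i,a}^{\pm1}]$, and a class is determined by its dominant monomials. Suitably normalized Drinfeld–Cartan generators $H_{j,n}$ have eigenvalue $H_{j,n}(m)=\sum_au_{j,a}a^n$ on the generalized eigenspace of a monomial $m=\prod Y_{j,a}^{u_{j,a}}$.

**(Q2)** [12, §6] Each monomial of $V_i$ other than the highest one, $Y_{i,1}$, involves only variables $Y_{j,q^e}$ with $e\in\mathbb Z_{>0}$, and is right-negative. Products of right-negative monomials are not dominant. The lowest monomial is $Y_{i^*,q^h}^{-1}$, where $i\mapsto i^*$ is an involution.

**(Q3)** [13] We have $R_{VW}=N_+DN_-$, where $N_+-1$ raises and $N_--1$ lowers the weight in $V$, both preserve total weight, and
$$D=\exp\Big(-\sum_{n>0}\sum_{i,j}\frac{G_{ij}(n)}n\,x^nH_{i,n}\otimes H_{j,-n}\Big)q^{-\bar T}.$$
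Also $\Delta H_{j,n}-H_{j,n}\otimes1-1\otimes H_{j,n}$ lowers the weight in $V$.

**(Q4)** [14] For irreducible $V,W$, divide $R_{VW}$ by its eigenvalue on the product of highest vectors and compose with the flip. The result $\check R_{VW}(x):V_x\otimes W\to W\otimes V_x$ is a rational intertwiner, with inverse $\check R_{WV}(1/x)$.

Put $g=q^{-2\rho}$ and $\kappa=\gamma^2q^{2h}$. Define
$$A(z)=(\pi_z\otimes1)(q^{T'}\mathcal R),\qquad B(z)=(\pi_z\otimes1)(q^{T'}\mathcal R_{21}),$$
$$X_V(z)=gA(\gamma z)B(z),\qquad t_V(z)=\operatorname{tr}_VX_V(z).$$
The mode $t_{V,n}$ lies in $\widetilde U$ and has weight $n\delta$, where $\delta$ is the null root. The series $t_V$ depends only on the class of $V$, and $t_{V_a}(z)=t_V(az)$.

**Lemma 1.** At every level, with $x=z/w$ and $R=R_{VW}$,
$$t_W(w)t_V(z)=\operatorname{tr}_{V\otimes W}\big(R(\kappa x)^{-1}R(x)\,X_{V_x\otimes W}(w)\big).\tag{1}$$
If $\kappa=1$, then $t_V(z)$ is central and $V\mapsto t_V(z)$ is a ring homomorphism (as in [4, 5]).

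*Proof.* Label $V,W$ by $1,2$. The Yang–Baxter equation gives
$$R(x)A_1(z)A_2(w)=A_2(w)A_1(z)R(x),$$
$$A_1(\gamma z)R(x)B_2(w)=B_2(w)R(\gamma^2x)A_1(\gamma z).$$
Write $R(\gamma^2x)=\sum a\otimes b$. The last expression is the image of $B_2A_1$ under the map $Y\mapsto\sum a_1Yb_2$. Since $(1\otimes S^{-1})\mathcal R=\mathcal R^{-1}$, this map is inverted by the analogous map built from $(1\otimes S)\mathcal R=(1\otimes S^2)\mathcal R^{-1}$, which acts as $g_2R(\kappa x)^{-1}g_2^{-1}$. Solving for $B_2A_1$ and using cyclicity of the trace for numerical matrices gives
$$\begin{aligned}t_W(w)A_1(\gamma z)&=\operatorname{tr}_2\big(R(\kappa x)^{-1}A_2(\gamma w)A_1(\gamma z)R(x)B_2(w)g_2\big)\\&=\operatorname{tr}_2\big(R(\kappa x)^{-1}R(x)A_1(\gamma z)A_2(\gamma w)B_2(w)g_2\big).\end{aligned}$$
Multiply by $B_1(z)g_1$ and take $\operatorname{tr}_1$. On $V\otimes W$ we have $A=A_1A_2$ and $B=B_2B_1$, so this is (1).

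Now let $\kappa=1$. Since $\mathcal R\mathcal R_{21}$ commutes with $\Delta^{op}(u)$,
$$X_V\cdot(\pi_z\otimes1)\Delta^{op}(u)=(\pi_zS^2\otimes1)\Delta^{op}(u)\cdot X_V.\tag{2}$$
Hence $t_Vu=\sum u_{(1)}\operatorname{tr}\big(\pi_z(S(u_{(3)})S^2(u_{(2)}))X_V\big)=ut_V$. Multiplicativity follows from (1). ∎

## 3. The center of $\widetilde U$

We analyze central elements by their leading terms in the triangular decomposition, in the spirit of Kac [15].

Let $U^0$ be the span of the $K_\mu$. Each $\phi\in\widetilde U$ is uniquely a series $\sum_\beta\phi_\beta$ with $\phi_\beta\in U^-\otimes U^0\otimes U^+_\beta$. Let $\lambda:U^0\to F$ be a $\Bbbk$-algebra homomorphism to a field. Let $M(\lambda)$ and $M'(\lambda)$ be the left and right Verma modules, with generators $v_\lambda$ and $v'_\lambda$. Applying $\lambda$ to the middle factor gives
$$\phi_\beta(\lambda)\in M(\lambda)\otimes_FM'(\lambda).$$
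Call $\lambda$ *generic* if it is the inclusion $U^0\to\operatorname{Frac}U^0$.

Write $t_{-\mu}$ for monomials in the negative modes $t_{i,-n}$, and $t_\nu$ for monomials in the positive modes. Let $d_k$ be the number of $t_\nu$ of weight $k\delta$.

**Lemma 2** (compare [5]). Let $\lambda$ be generic. If $c\ne-h$, the singular vectors of $M(\lambda)$ are the multiples of $v_\lambda$. If $c=-h$, they occur only in degrees $-k\delta$, where they span a space of dimension at most $d_k$. The analogous statements hold for $M'(\lambda)$.

*Proof.* These statements hold for classical Verma modules of sufficiently general highest weight and level $c$. The possible degrees are given by the Kac–Kazhdan theorem [16]. The dimension is given by the theorem that the Feigin–Frenkel center produces all homomorphisms $M(\lambda-k\delta)\to M(\lambda)$ [17].

Let $\mathcal O$ be the local ring at $q=1$, with $q^c$ adjoined. The $\mathcal O$-form of $U^-$ generated by the $f_i$ is free in each degree and specializes to the classical algebra [11]. In a basis of this form, the $e_i$ act by matrices over $\mathcal O[K_{\alpha_j}^{\pm1},(K_{\alpha_j}-1)/(q-1)]$. These matrices specialize to the classical ones at any weight of level $c$. Specialization cannot decrease the dimension of a kernel. For $M'$, apply $\iota$. ∎

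Assume $c=-h$ until further notice. The next lemma controls denominators.

**Lemma 3.** Let $\lambda:U^0\to\operatorname{Frac}(U^0/\mathfrak p)$, where $\mathfrak p$ is a prime of height at most one. Then the vectors $t_{-\mu}v_\lambda$ are linearly independent, and so are the vectors $v'_\lambda t_\nu$.

*Proof.* Put $y^\mu=q^{-2(\rho,\mu)}\lambda(K_{-2\mu})$, and define
$$u_V^-(z)=\operatorname{tr}_V\big(y^{\rm wt}(\pi_z\otimes1)\Theta\big),\qquad u^+_V(z)=\operatorname{tr}_V\big(y^{\rm wt}(\pi_z\otimes1)\Theta_{21}\big).$$
Then $t_V(z)v_\lambda=u^-_V(\gamma^2z)v_\lambda$ and $v'_\lambda t_V(z)=v'_\lambda u_V^+(\gamma z)$. For $n>0$, let $u^\pm_{i,n}\in U^\pm\otimes F$ be the coefficient of $z^{\mp n}$ in $u^\pm_{V_i}$. Since the $t_{i,n}$ are central, each of the two families $u^\pm_{i,n}$ is commutative. We must show that each is algebraically independent.

It suffices to treat either one. Indeed $\iota(u^+_V(z))=u^-_{V^\iota}(1/z)$, where $V^\iota$ is the dual space with action through $\iota$. The module $V_i^\iota$ is irreducible of highest weight $\omega_i$, so it is $(V_i)_b$ for some $b$. Thus $\iota(u^+_{i,n})=b^nu^-_{i,n}$.

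Evaluate $u^-_V(z)$ on the highest line of an irreducible module $W$, with highest monomial $m_W$. By (Q3), the result is
$$\sum_{m}y^{{\rm wt}\,m}\exp\sum_{j,\,n>0}H_{j,n}(m)\eta_{j,n}z^n,\qquad\eta_{j,n}=-\frac1n\sum_lG_{jl}(n)H_{l,-n}(m_W).$$
Here and below, $m$ runs over the monomials of $V$ with multiplicity. The $H_{l,-n}(m_W)$ are power sums of arbitrary multisets, and $G(n)$ is invertible. So, as $W$ varies, any finite set of the $\eta_{j,n}$ takes a Zariski dense set of values.

For $n\ne0$, put $J_{ij}(n)=\sum_{m\text{ in }V_i}y^{{\rm wt}\,m}H_{j,n}(m)$. The value of $u^-_{i,n}$ is $\sum_jJ_{ij}(n)\eta_{j,n}$ plus a polynomial in the $\eta_{j,n'}$ with $n'<n$. Hence the $u^-_{i,n}$ are independent if $\det J(n)\neq0$ for all $n>0$.

Similarly, evaluate $u^+_V$ on lowest lines, using (Q3) for $R_{WV}$ and the last part of (Q2). This shows that the $u^+_{i,n}$ are independent if $\det J(-n)\ne0$ for all $n>0$.

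It remains to show that $\det J(n)$ and $\det J(-n')$, for $n,n'>0$, cannot both vanish modulo $\mathfrak p$. Put $x_j=y^{-\alpha_j}$. By (Q2), $\det J(n)=y^\rho\,\Pi(q^n,x)$ for a polynomial $\Pi$ over $\mathbb Z$ with
$$\Pi(0,x)=\Pi(q,0)=1.$$
Let $Q\in\mathbb C(q)[x]$ be the greatest common divisor of $\Pi(q^n,x)$ and $\Pi(q^{-n'},x)$, normalized to have constant term $1$. By Gauss's lemma, $Q$ divides the first polynomial in $\mathbb C[q][x]$ and the second in $\mathbb C[q^{-1}][x]$. So $Q\in\mathbb C[x]$, and setting $q=0$ gives $Q=1$. Since $U^0$ is finite over $\Bbbk[x^{\pm1}]$, the common zero set has codimension at least two. ∎

The next lemma gives Weyl symmetry. Let $|\delta|$ be the height of $\delta$.

**Lemma 4.** Let $\phi$ be central, with scalars extended to $F$, and suppose $\phi_\beta=0$ unless $\beta\ge k\delta$. Let $1\le i\le r$, let $n>3k|\delta|$, and suppose $\lambda(K_{\alpha_i})=\pm q_i^{n-1}$. Put $\lambda'(K_\mu)=q^{-n(\alpha_i,\mu)}\lambda(K_\mu)$. If $\phi_{k\delta}(\lambda')=0$, then $\phi_{k\delta}(\lambda)=0$.

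*Proof.* Write $e=e_i$ and $f=f_i$. Let $\mathcal M$ be the module generated by a vector $v_0$ of weight $\lambda$, subject to $U^+_\beta v_0=0$ for $\beta\not\le k\delta$. Thus
$$\mathcal M=U^-\otimes\bigoplus_{\beta\le k\delta}U^+_\beta.$$
Give $v_0$ degree $-k\delta$, so that all degrees in $\mathcal M$ are $\le0$. Then $\phi v_0=\phi_{k\delta}(\lambda)\in U^-\mathcal M_0$, and $\phi e^jv_0=0$ for $j>0$.

Define $a_0=1$ and $a_{j-1}\pm[j]_{q_i}[n+j]_{q_i}a_j=0$. Then $v=\sum_ja_jf^je^jv_0$ is killed by $e$, and $\phi v=\phi v_0$. The vector $v_1=f^nv$ is also killed by $e$, and has weight $\lambda'$. For degree reasons, only the components $\phi_{k\delta+j\alpha_i}$ can act nontrivially on $v_1$. The one with $j=0$ acts by zero, by hypothesis. Therefore
$$f^n\phi v_0=\phi v_1\in U^-\mathcal S,\qquad\mathcal S=\sum_{j>0}U^+_{k\delta+j\alpha_i}v_1.$$

By the Serre relations, any word in the $e_l$ is a combination of words in which each letter other than $e$ is immediately preceded by at most three copies of $e$. Hence $U^+_{k\delta+j\alpha_i}\subset U^+e$ for $j\ge n$. So $\mathcal S$ is a graded $e$-stable space, concentrated in degrees $-j\alpha_i$ with $0<j<n$.

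The $U_{q_i}(sl_2)$-module $\Sigma=\bigoplus_j\mathcal M_{-j\alpha_i}$ has a Verma flag with highest weights $\pm q_i^{n-1-2j}$, where $0\le j\le k|\delta|$. The Casimir eigenvalue for $j=0$ differs from all the others. Hence $\Sigma=\Sigma_0\oplus\Sigma_1$ as a module, with $\Sigma_0=F[f]\mathcal M_0$.

On $\Sigma_0$, the operator $e$ is injective in degrees $-j\alpha_i$ with $0<j<n$. So the projection of $\mathcal S$ to $\Sigma_0$ vanishes, and $\mathcal S\subset\Sigma_1$. Finally,
$$U^-\Sigma=U^-\otimes_{F[f]}\Sigma=U^-\Sigma_0\oplus U^-\Sigma_1,$$
and $f^n\phi v_0$ lies in both summands. It is therefore zero. Since $\mathcal M$ is free over the domain $U^-$, we get $\phi v_0=0$. ∎

**Proof of Theorem B(2).** Let $\phi\ne0$ be central, and let $\beta$ be minimal with $\phi_\beta\ne0$. The $\beta$-component of $[e_i,\phi]=0$ and the $(\beta-\alpha_i)$-component of $[\phi,f_i]=0$ say that
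$$\phi_\beta(\lambda)\in\operatorname{Sing}M(\lambda)\otimes\operatorname{Sing}M'(\lambda).\tag{3}$$
By Lemma 2, $\beta=k\delta$ for some $k$. The minimal $\beta$ is therefore unique, and $\phi$ is supported in degrees $\ge k\delta$.

By Lemmas 2 and 3, for generic $\lambda$ there is a finite expansion
$$\phi_{k\delta}(\lambda)=\sum_{\mu,\nu}c_{\mu\nu}\;t_{-\mu}v_\lambda\otimes v'_\lambda t_\nu,\qquad c_{\mu\nu}\in\operatorname{Frac}U^0,$$
with $t_\nu$ of weight $k\delta$. The tensor multiplying $c_{\mu\nu}$ is the $k\delta$-component of $t_{-\mu}t_\nu$.

*The coefficients are regular.* Suppose some of them have a pole along a height one prime $\mathfrak p$. Clearing the highest pole and reducing modulo $\mathfrak p$ contradicts Lemma 3. So $c_{\mu\nu}\in U^0$, and the expansion holds for every $\lambda$.

*The coefficients are invariant.* Put $\widehat K_\mu=q^{(\rho,\mu)}K_\mu$. Fix $1\le i\le r$ and $\xi$ with $\xi^{2\ell}=1$. For large $n$, let $\lambda$ be the generic point of a component of the hypersurface $\widehat K_{\alpha_i/\ell}=\xi q_i^{n/\ell}$. Apply Lemma 4 to
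$$\phi-\sum\lambda'(c_{\mu\nu})\,t_{-\mu}t_\nu.$$
Together with Lemma 3, it gives $\lambda(c_{\mu\nu})=\lambda'(c_{\mu\nu})$. On this hypersurface, $\lambda'$ is the composite of $\lambda$ with the automorphism
$$\widehat K_\mu\mapsto\xi^{\ell\langle\mu,\alpha_i^\vee\rangle}\widehat K_{s_i\mu}.\tag{4}$$
This automorphism does not depend on $n$, and infinitely many $n$ are allowed. So it fixes $c_{\mu\nu}$.

Varying $i$ and $\xi$, we find that $c_{\mu\nu}$ is a Weyl-invariant combination of the $\widehat K_{-2\mu}=y^\mu$ with $\mu\in P$. It is thus a unique polynomial $P_{\mu\nu}$ in the ordinary characters $\operatorname{ch}V_j(y)$. These characters are the $0$-components of the $t_{j,0}$.

The central element
$$\phi-\sum P_{\mu\nu}(t_{1,0},\dots,t_{r,0})\,t_{-\mu}t_\nu$$
has zero $k\delta$-component, so it is supported in degrees $\ge(k+1)\delta$. Iterating gives a convergent expansion of $\phi$. Uniqueness follows by applying Lemma 3 at the lowest $k$ occurring in a relation. ∎

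**Proof of Theorem B(1).** Let $c\ne-h$ and let $\phi\neq0$ be central. By (3) and Lemma 2, $\phi_0$ is a nonzero element of $U^0$, and $\phi$ acts on $M(\lambda)$ by $\lambda(\phi_0)$. The singular vectors $f_i^nv_\lambda$ on the hypersurfaces above show that $\phi_0$ is invariant under (4). For $i=0$, the same argument gives invariance under
$$\widehat K_\mu\mapsto q^{(c+h)\langle\mu,\theta^\vee\rangle}\widehat K_{s_\theta\mu}.$$
So every $\mu$ occurring in $\phi_0$ is orthogonal to the Weyl orbit of $\theta$, and $\phi_0\in\Bbbk$. The central element $\phi-\phi_0$ has zero $0$-component, so it vanishes. ∎

## 4. The Poisson bracket

Let $V,W$ be irreducible, and put $r_{VW}(x)=R_{VW}(x)^{-1}\,x\,\partial_xR_{VW}(x)$. For $u$ in the level zero algebra, define
$$\Psi(u)=\operatorname{tr}_{V_x\otimes W}\big(r_{VW}(x)u\big)-\operatorname{tr}_{W\otimes V_x}\big(r_{WV}(1/x)u\big).$$
Take $\kappa=1+\varepsilon$ in (1), for both orders of $V$ and $W$. The terms without $r$ agree, because the two tensor products have the same class. Hence
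$$\{t_V(z),t_W(w)\}=\Psi\big(X(w)\big).\tag{5}$$
The right side is well defined: modulo $I_n$, each coefficient of $X(w)$ on these modules is a finite sum of level zero operators tensored with elements of $U$.

For monomials $m,m'$, put
$$f_{m,m'}(x)=-\sum_{n\ne0}\sum_{i,j}G_{ij}(n)H_{i,n}(m)H_{j,-n}(m')x^n.$$
The matrix $G(n)$ is symmetric and odd in $n$. So in $\mathcal H$ we have $\{m(z),m'(w)\}=f_{m,m'}(z/w)\,m(z)m'(w)$. We now compute $\Psi$ in two ways.

**Lemma 5.** There are classes $C_a$ $(a\in\Bbbk^\times)$ in the Grothendieck ring, almost all zero, such that for every $u$
$$\Psi(u)=f_{m_V,m_W}(x)\operatorname{tr}_{V_x\otimes W}u-\sum_a\delta(x/a)\operatorname{tr}_{C_a}u.$$

*Proof.* The scalar factors removed in (Q4) give the first term. By (Q4), the remainder is the expansion at $0$ minus the expansion at $\infty$ of $x\Phi(x)$, where
$$\Phi=\operatorname{tr}(\check R^{-1}\check R'u),\qquad\check R=\check R_{VW}.$$
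Near $x=a$, take the Smith form $\check R=P_1\Lambda P_2$. Here $P_1,P_2$ are regular and invertible, and $\Lambda=\operatorname{diag}((x-a)^{j_l})$. Then
$$\Phi=\operatorname{tr}(P_1'P_1^{-1}\,\check Ru\check R^{-1})+\operatorname{tr}(P_2^{-1}P_2'u)+\operatorname{tr}(\Lambda^{-1}\Lambda'\,P_2uP_2^{-1}).$$
The first two terms are regular, since $\check Ru\check R^{-1}$ is the action of $u$ on $W\otimes V_x$.

Let $F^j\subset V_a\otimes W$ consist of the values $v(a)$ of the regular vectors $v(x)$ for which $\check Rv$ has order at least $j$. This is the Jantzen filtration of the $R$-matrix (compare [18]). It consists of submodules, and $P_2(a)F^j$ is spanned by the basis vectors with $j_l\ge j$. So the third term has at most a simple pole, with residue $\operatorname{tr}_{C_a}u$, where
$$C_a=\sum_jj\,[F^j/F^{j+1}].$$
The two expansions of $x/(x-a)$ differ by $-\delta(x/a)$, which gives the formula. ∎

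**Lemma 6.** Let $u$ be a polynomial in the $K_\mu$ and $H_{j,n}$. Then
$$\Psi(u)=\sum_{m,m'}f_{m,m'}(x)\,u(m_xm').$$
Here $m,m'$ run over the monomials of $V,W$, and $u(m_xm')$ is the eigenvalue of $u$ for the corresponding monomial of $V_x\otimes W$.

*Proof.* Use (Q3), with $R=R_{VW}$. The operator $\Delta u$ is block triangular in the same direction as $N_-$. The operator $R\,\Delta u\,R^{-1}=\Delta^{op}u$ is block triangular in the same direction as $N_+$. We have
$$\operatorname{tr}(R^{-1}R'\Delta u)=\operatorname{tr}(N_+'N_+^{-1}\Delta^{op}u)+\operatorname{tr}(N_-^{-1}N_-'\Delta u)+\operatorname{tr}(N_-^{-1}D^{-1}D'N_-\Delta u).$$
The first two traces vanish by strict triangularity. The third depends only on diagonal blocks. It is the sum over $(m,m')$ of $u(m_xm')$ times the eigenvalue of $D^{-1}D'$. Combining this with the same computation for $R_{WV}$ proves the claim. ∎

**Proof of Theorem B(3).** By (5) and Lemmas 1 and 5,
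$$\{t_V(z),t_W(w)\}=f_{m_V,m_W}(z/w)\,t_V(z)t_W(w)-\sum_a\delta\Big(\frac z{aw}\Big)t_{C_a}(w).\tag{6}$$
Now apply $\Psi$ coefficientwise to
$$u=y^{\rm wt}\exp\sum_{j,\,n\ne0}\xi_{j,n}H_{j,-n}w^{-n}.$$
The trace of this operator on any module is its $q$-character $\chi(w)$. Lemma 6 gives $\Psi(u)=\{\chi_V(z),\chi_W(w)\}$. Lemma 5 then gives (6) with $\chi$ in place of $t$.

By Theorem B(2) and (Q1), the assignment $t_V\mapsto\chi_V$ defines a continuous algebra homomorphism. We have just shown that it preserves brackets of generators. Both brackets are continuous in each argument, so it is Poisson.

For injectivity, take the part of lowest degree in the $\xi_{j,n}$, $n>0$, of the image of $\sum P_\nu t_\nu$. It is obtained from the terms with $t_\nu$ of lowest weight by the following substitutions:

- $t_{i,0}$ becomes $\operatorname{ch}V_i(y)$;
- for $n\neq0$, $t_{i,n}$ becomes $\sum_jJ_{ij}(-n)\xi_{j,n}$ plus a polynomial in modes of the same sign and smaller absolute value.

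These elements are algebraically independent, because every $\det J(n)$ is nonzero. ∎

**The formula in type $A$.** We show that (6) becomes the formula of Theorem A(3) for $V=V_k$ and $W=V_l$ with $k\le l$. This free field identity goes back to [6]. The first term is the value of $G_{kl}(n)$.

Put $\mathsf A_i(z)=Y_i(qz)Y_i(q^{-1}z)/Y_{i-1}(z)Y_{i+1}(z)$, with $Y_0=Y_N=1$. Then
$$\{\mathsf A_i(z),Y_j(w)\}=\delta_{ij}\big(\delta(qw/z)-\delta(w/qz)\big)\mathsf A_i(z)Y_j(w).$$
The monomials of $V_k$ are the products $\prod_{b=1}^k\Lambda_{i_b}(q^{k+1-2b}z)$ over $i_1<\dots<i_k$ [7]. Here $\Lambda_1=Y_1$ and $\Lambda_{i+1}(z)=\Lambda_i(z)\mathsf A_i(q^iz)^{-1}$.

By (Q1), it suffices to find the dominant monomials in each $C_a$. By (Q2), these come from pairs in which one monomial is highest. If both are highest, there is no contact term. If the second is $Y_l(w)$, the first must have $Y_l^{-1}$ as its only inverse factor. So it is
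$$Y_{k-j}(q^jz)\,Y_l(q^{l-k+2j}z)^{-1}\,Y_{l+j}(q^{l-k+j}z),\qquad1\le j\le\min(k,N-l),$$
and the product is dominant only at $w=q^{l-k+2j}z$.

Relative to $Y_k(z)$, this monomial contains the factors $\mathsf A_l(q^ez)^{-1}$ for $e=l-k+1,\,l-k+3,\dots,\,l-k+2j-1$. Their contributions telescope to
$$\delta(w/q^{l-k+2j}z)-\delta(w/q^{l-k}z).$$
So the coefficient of the first delta function has the single dominant monomial $Y_{k-j}(q^jz)Y_{l+j}(q^{-j}w)$. By the same classification of dominant products, this is also the only dominant monomial of $\chi_{V_{k-j}}(q^jz)\chi_{V_{l+j}}(q^{-j}w)$. This gives the second line of the formula. Exchanging the roles of the two monomials gives the third. ∎

## 5. The elliptic algebra

Let $\mathfrak g=sl_N$, and let $\tau$ be the rotation of the affine Dynkin diagram. In tensor products, $c_j$ denotes the central element of the $j$-th factor. Let $\hat\rho$ be the isotropic element of the affine Cartan subalgebra that gives the principal grading. Write
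$$T=\widetilde T+T_0,\qquad\widetilde T=(\hat\rho\otimes c+c\otimes\hat\rho)/N,\qquad\mathcal R^\circ=q^{\widetilde T}\mathcal R.$$
Here $T_0$ is the canonical element of $\{c,\hat\rho\}^\perp$, on which $1-\tau$ is invertible. Put $\Omega=(\tau(1-\tau)^{-1}\otimes1)T_0$, so that
$$(\tau\otimes1)(\Omega+T_0)=\Omega.\tag{7}$$

### 5.1. The twist

Let $s$ be a formal variable. Adjoin a group-like symbol $\sigma$ with $\sigma u\sigma^{-1}=s^{|u|}\tau(u)$, and put $\Gamma=\sigma q^{2c\hat\rho/N}$. Then $\Delta\Gamma=\Gamma_1\Gamma_2q^{2\widetilde T}$. The twist $E=E(s)$ is defined by the difference equation of [10]:
$$E=\operatorname{Ad}\Gamma_1\big(E\,(\mathcal R^\circ)^{-1}\big),\qquad E=\sum_{n\ge0}E_n,\quad E_0=q^\Omega,\tag{8}$$
where $E_n$ has degree $(n,-n)$.

In degree $0$, equation (8) is (7). In degree $n>0$, conjugation by $\Gamma_1$ supplies a factor $s^n$. So there is a unique solution, and $s^n$ divides $E_n$. By uniqueness, $E$ is invariant under $\tau\otimes\tau$, so it commutes with $\Delta\Gamma$. Both counits send $E$ to $1$.

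In [10] the leading term is taken to be $1$. We keep the Cartan factor that (8) requires, as in [19]. We therefore include a proof of the cocycle identity, following the method of [19].

**Lemma 7.** $E_{12}(s)\,(\Delta\otimes1)E(s)=E_{23}(sq^{2c_1/N})\,(1\otimes\Delta)E(s)$.

*Proof.* Call the two sides $\mathcal X$ and $\mathcal Y$. They are series with components of degree $(a,b-a,-b)$, where $a,b\ge0$. Put
$$\mathcal K'=(1\otimes\Delta)(\Gamma_1\mathcal R^\circ),\qquad\mathcal K''=(\Delta\otimes1)(\Gamma_1\mathcal R^\circ),$$
and let $\alpha=\Gamma_1q^{\widetilde T_{12}+\widetilde T_{13}}$ and $\beta=(\Delta\Gamma)_{12}\,q^{\widetilde T_{13}+\widetilde T_{23}}$. Then
$$\mathcal K'\mathcal K''=\alpha\mathcal R_{13}\beta\,\mathcal R_{12}\mathcal R_{13}\mathcal R_{23},\qquad\mathcal K''\mathcal K'=\beta\mathcal R_{13}\alpha\,\mathcal R_{23}\mathcal R_{13}\mathcal R_{12}.$$
These are equal by the Yang–Baxter equation, because $\alpha^{-1}\beta=\Gamma_2q^{\widetilde T_{12}+\widetilde T_{23}}$ commutes with $\mathcal R_{13}$. So the operators
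$$\mathsf F'(Y)=\Gamma_1Y\mathcal K'^{-1},\qquad\mathsf F''(Y)=(\Delta\Gamma)_{12}Y\mathcal K''^{-1}$$
commute. They supply factors $s^a$ and $s^b$ respectively. Hence a fixed point of $\mathsf F'$ is determined by its part with $a=0$, and a fixed point of $\mathsf F''$ by its part with $b=0$. A common fixed point is determined by its part with $a=b=0$.

By (8), $\mathsf F'\mathcal Y=\mathcal Y$ and $\mathsf F''\mathcal X=\mathcal X$. Write $E^*=E_{23}(sq^{2c_1/N})$. By (7) and (8), the $a=0$ part of $\mathsf F''\mathcal Y$ is
$$\operatorname{Ad}(\Delta\Gamma)_{12}\big(E^*(\mathcal R^\circ_{23})^{-1}q^{\Omega_{12}+\Omega_{13}+T_{0,13}}\big)=E^*q^{\Omega_{12}+\Omega_{13}}.$$
This is also the $a=0$ part of $\mathcal Y$, so $\mathsf F''\mathcal Y=\mathcal Y$. Likewise, the $b=0$ part of $\mathsf F'\mathcal X$ is
$$\operatorname{Ad}\Gamma_1\big(E_{12}(\mathcal R_{12}^\circ)^{-1}q^{\Omega_{13}+\Omega_{23}+T_{0,13}}\big)=E_{12}q^{\Omega_{13}+\Omega_{23}},$$
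so $\mathsf F'\mathcal X=\mathcal X$. Both $\mathcal X$ and $\mathcal Y$ have $a=b=0$ part $q^{\Omega_{12}+\Omega_{13}+\Omega_{23}}$, so they are equal. ∎

Put $s'=sq^{2c/N}$, $p=s'^N$, and
$$\mathcal R_s=E_{21}\mathcal RE^{-1},\qquad\mathcal L^+=q^{\widetilde T}\mathcal R_s,\qquad\mathcal L^-=(\mathcal L^+_{21})^{-1}.$$
From now on, spectral parameters $\zeta$ refer to the principal evaluation $u\mapsto\zeta^{|u|}\pi(u)$. Evaluating the first factor of $\mathcal L^\pm$ gives $L^\pm(\zeta)$. For $N\geq3$, the algebra $\mathcal A$ is $U[[s']]$, with $\ell=N$, equipped with these $L$-operators.

Apply Lemma 7 to the orderings $123$, $132$ and $312$, with $c_1=c_2=0$. This gives the fusion rule
$$\mathcal L^+_{13}\mathcal L^+_{23}=E_{12}(s')\,(\Delta\otimes1)(\mathcal L^+)\,E_{12}(s)^{-1}.\tag{9}$$
Since $\mathcal R\Delta=\Delta^{op}\mathcal R$, it follows that
$$\mathcal R_{s'}L_1^+L_2^+=L_2^+L_1^+\mathcal R_s.\tag{10}$$
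By (8), $\mathcal L^+=\operatorname{Ad}q^{\widetilde T}(E_{21})\cdot\operatorname{Ad}\Gamma_1^{-1}(E^{-1})$. Flip and invert this identity, and use that $E_{21}$ commutes with $\Delta\Gamma$. We obtain
$$\mathcal L^-=\operatorname{Ad}(\Gamma_1q^{\widetilde T})\,\mathcal L^+.\tag{11}$$

### 5.2. The RLL algebra for $N=2$

The algebra of [9] is generated $p^{1/2}$-adically by the entries of matrices $\bar L_n$, which are diagonal for even $n$ and off-diagonal for odd $n$. Put $L(\zeta)=\sum_n(-p^{1/2})^{\max(n,0)}\bar L_n\zeta^{-n}$. The relations are
$$R^+L_1L_2=L_2L_1R^{+*},\qquad L_{++}(\zeta/q)L_{--}(\zeta)-L_{-+}(\zeta/q)L_{+-}(\zeta)=q^{c/2}.$$
Here $R^+$ is Baxter's matrix, and $R^{+*}$ is the same matrix with $p^{1/2}$ replaced by $p^{1/2}q^{-c}$. Each coefficient relation is divided by the power of $p^{1/2}$ that divides it, as is implicit in [9, Proposition 1]. One sets $L^+(\zeta)=L(q^{c/2}\zeta)$ and $L^-(\zeta)=\sigma^xL(-p^{1/2}\zeta)\sigma^x$.

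**Proposition 8.** With $s'=-p^{1/2}$ and $\ell=1$, there is a degree-preserving isomorphism $\mathcal A\cong U[[s']]$. It matches the two pairs of operators $L^\pm$ up to a common scalar. The same holds over $\Bbbk[\varepsilon]/(\varepsilon^2)$.

*Proof.* Matrices of eight-vertex shape, with entries $a,b,c,d$, form a commutative algebra. Their eigenvalues are $a\pm d$ and $b\pm c$, and for our matrices $\zeta\mapsto-\zeta$ exchanges the two signs. Conjugation by $\sigma^x\otimes1$ exchanges $a+d$ with $b+c$. For $\mathcal R^\circ$ on $\mathbb C^2\otimes\mathbb C^2$, these two eigenvalues are [10, §3]
$$u(\zeta)=\frac{q^{-1/2}(q^2\zeta^2;q^4)_\infty^2}{(\zeta^2;q^4)_\infty(q^4\zeta^2;q^4)_\infty},\qquad v(\zeta)=u(\zeta)\frac{q+\zeta}{1+q\zeta}.$$
By (8), the corresponding eigenvalues of $E(s')$ are, up to constants,
$$\bar\alpha(\zeta)=\prod_{j\ge1\text{ odd}}\frac{v(0)}{v(s'^j\zeta)}\prod_{j\ge2\text{ even}}\frac{u(0)}{u(s'^j\zeta)}$$
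and the series $\bar\beta(\zeta)$ obtained by exchanging $u$ and $v$. Thus $\mathcal R_{s'}$ has eigenvalues
$$u(\zeta)\,\bar\alpha(\zeta^{-1})/\bar\alpha(\zeta),\qquad v(\zeta)\,\bar\beta(\zeta^{-1})/\bar\beta(\zeta).$$
These are exactly the formulas defining $R^+$ in [9, §2]. Likewise $\mathcal R_s=R^{+*}$. So (10) is the RLL relation, and (11) is the stated relation between $L^+$ and $L^-$.

The parity condition holds by the grading. The coefficient of $\zeta^{-n}$ in $L^+$ is divisible by $s^n$, because $E_n$ is. Since $\Omega=-T_0/2$ is symmetric, $q^\Omega$ enters $L^\pm$ only by conjugation. So the entries lie in $U[[s']]$ with $\ell=1$.

The covector $\langle+-|-\langle-+|$ is invariant on $\mathbb C^2_{\zeta/q}\otimes\mathbb C^2_\zeta$, and it is an eigenvector of $E$. By (9), the quantum determinant is therefore a scalar in $1+s\Bbbk[[s]]$. After rescaling $L$, we obtain a homomorphism $\mathcal A\to U[[s']]$.

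Modulo $s'$, the operators $L^\pm$ of $\mathcal A$ satisfy the trigonometric RLL relations with fixed quantum determinant [9, §4]. By the Ding–Frenkel theorem [20], in the normalization of [6, §5], those relations define $U$. So we have maps
$$U\twoheadrightarrow\mathcal A/s'\mathcal A\to U.$$
Both maps match the zero modes with multiples of $K_{\omega_1}^{\pm1}$. Both match the modes of degree $\pm1$ with the Chevalley generators, up to invertible factors from $U^0$. By the triangular decomposition, the composite is bijective.

Our homomorphism is therefore an isomorphism modulo $s'$. Its source is complete, and its target is complete and torsion free, so it is an isomorphism. Over the dual numbers, the target is flat and the map is an isomorphism modulo $\varepsilon$, so it is again an isomorphism. ∎

### 5.3. The elliptic traces

**Proposition 9.** For $c=-N$ and irreducible $V$,
$$\operatorname{tr}_VL^+(q^{-1}\zeta)L^-(\zeta)^{-1}=t_V(\zeta^N).$$

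*Proof.* The matrix $X_E=L^+(q^{c/N}\zeta)L^-(\zeta)^{-1}$ is the evaluation of
$$q^{2\widetilde T}\mathcal R_s(\mathcal R_s)_{21}=\operatorname{Ad}q^{2\widetilde T}(E_{21})\cdot q^{2\widetilde T}\mathcal R\mathcal R_{21}\cdot E_{21}^{-1}.$$
Let $X$ be the evaluation of the middle factor. On $V\otimes U$ we have $2(\widetilde T-T')=-2\rho\otimes1$. So $X$ is conjugate to $X_V(\zeta^N)$ by $\zeta^\rho$, and $\operatorname{tr}X=t_V(\zeta^N)$.

Also, $\operatorname{Ad}q^{2\widetilde T}$ acts as $S^2$ on the factor $V$. Now place $\widetilde U$ first. By (2), $X:\widetilde U\otimes V\to\widetilde U\otimes V^{**}$ is an intertwiner, and $X_E=EXE^{-1}$.

Tensor on the right with $V^*$. The map $X\otimes1$ intertwines $(\Delta\otimes1)E$, so Lemma 7 gives
$$E_{23}(s')^{-1}(X_E\otimes1)E_{23}(s')=(1\otimes\Delta)(E)\,(X\otimes1)\,(1\otimes\Delta)(E)^{-1}.$$
Compose with the coevaluation $\Bbbk\to V\otimes V^*$ and the evaluation $V^{**}\otimes V^*\to\Bbbk$. Both are intertwiners, so the right side becomes $\operatorname{tr}X$.

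On level zero modules, $E(s')=\sum a\otimes b$ is an ordinary Drinfeld twist. Put $Q=\sum aS(b)$ and write $E(s')^{-1}=\sum\bar a\otimes\bar b$. The standard twist identities [21] are
$$Q^{-1}=\sum S(\bar a)\bar b,\qquad\Delta Q=E(s')^{-1}(Q\otimes Q)(S\otimes S)\big(E_{21}(s')^{-1}\big).$$
By the first identity, the left side becomes $\operatorname{tr}(X_E\varpi)$, where $\varpi=QS(Q)^{-1}$. It remains to show that $\varpi$ acts as $1$ on $V$.

Since $E$ has total degree zero, it is fixed by $S^2\otimes S^2$. The second identity then gives
$$\Delta\varpi=E(s')^{-1}(\varpi\otimes\varpi)E(s').$$
The element $\varpi$ has degree zero and is $\tau$-invariant. On the vector representation it is therefore diagonal, independent of the spectral parameter, and commutes with the cyclic shift. So it is a scalar $\varpi_0$. Since $E_0=q^\Omega$, we have $\varpi_0\equiv1$ modulo $s$.

It follows that $\varpi$ acts by $\varpi_0^n$ on any tensor product of $n$ vector representations. One such product with $n=N$ contains the trivial module. Hence $\varpi_0^N=1$, and so $\varpi_0=1$. Every irreducible $V$ is a subquotient of a product of vector representations, so $\varpi$ acts as $1$ on it. ∎

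**Proof of Theorem A.** We have $\widetilde{\mathcal A}=\widetilde U[[s']]$, compatibly with first-order variation of the level. This holds by Proposition 8 for $N=2$ and by definition for $N\ge3$. The center is therefore the ring of power series over the center of $\widetilde U$, with the bracket extended linearly.

Parts (1) and (2) follow from Theorem B and Proposition 9. Part (3) is the type $A$ form of (6) established in §4. That formula is unchanged by a common rescaling of the spectral parameters, so for $N=2$ it applies to the current of [1]. ∎
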